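\documentclass[leqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ver}{\mathcal{V}}
\newcommand{\Edg}{\mathcal{E}}
\newcommand{\Bath}{\mathcal{B}}
\newcommand{\Sub}{\mathcal{S}}
\newcommand{\Mart}{\mathcal{M}}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Oscillators on an arbitrary graph]{Existence and uniqueness of an
invariant measure for anharmonic oscillators on an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite networks of strongly anharmonic oscillators, some of which are
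coupled to heat baths at arbitrary temperatures. A stationary state was known
to exist when the graph can be uncovered from the baths one vertex at a time.
We remove this restriction. On every connected graph, for every nonempty set
of baths and for generic polynomial springs of even degree $k\ge4$, there is a
unique stationary state and it attracts exponentially fast. For quartic springs
we also give an explicit sufficient condition: Kalman's rank condition modulo
$3$. It covers arbitrarily large homogeneous Fermi--Pasta--Ulam crystals, in
dimensions two and three, with a bath at a corner. The proofs combine the high
energy scaling used by Carmona for chains with a study of the complex algebraic
varieties left invariant by the limit system.
\end{abstract}

\subjclass{Primary 82C05, 60H10; Secondary 37F75, 93B07}
\keywords{oscillator network; heat bath; invariant measure; Darboux point}
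\maketitle

\section{Introduction}

Let $G=(\Ver,\Edg)$ be a connected simple graph with $N\ge2$ vertices. Each
vertex $v$ carries a particle of mass $m_v>0$, position $q_v\in\R^n$ and
momentum $p_v\in\R^n$. Each edge $e=(u,v)$, oriented arbitrarily, is a spring
of elongation $\delta_eq=q_u-q_v$. The energy is
\[
H=\sum_{v\in\Ver}\frac{|p_v|^2}{2m_v}+\Phi(q),\qquad
\Phi(q)=\sum_{v\in\Ver}V_v(q_v)+\sum_{e\in\Edg}U_e(\delta_eq).
\]
The following assumption is in force throughout.

\smallskip
\textbf{(H1): Polynomial growth.} There is an even integer $k\ge4$ such that
every $U_e$ is a polynomial of degree $k$ with positive definite leading form
$\hat U_e$. Every $V_v$ is either zero or a polynomial of degree
$k_v\in[2,k]$ with positive definite leading form.

\smallskip
The main example is the Fermi--Pasta--Ulam network: $n=1$, $k=4$ and
$U_e(x)=\frac12x^2+\frac13\alpha_ex^3+\frac14a_ex^4$ with $a_e>0$, the pinning
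being quartic, harmonic or absent.

The particles of a nonempty set $\Bath\subset\Ver$ are coupled to Langevin
baths, with frictions $\gamma_b>0$ and temperatures $T_b>0$:
\begin{equation}\left\{
\begin{aligned}
dq_v&=m_v^{-1}p_v\,dt,\\
dp_v&=-\nabla_{q_v}\Phi\,dt&&(v\notin\Bath),\\
dp_b&=(-\nabla_{q_b}\Phi-\gamma_bp_b)\,dt+\sqrt{2\gamma_bm_bT_b}\,dB_b&&(b\in\Bath).
\end{aligned}\right.\tag{$S$}
\end{equation}
The $B_b$ are independent Brownian motions in $\R^n$. If all the $V_v$ vanish,
the network is \emph{unpinned} and positions are taken modulo a common
translation. In both cases $H$ has compact sublevel sets.

Let $M$ be the diagonal matrix of masses, let $\hat\Phi$ be the homogeneous part
of degree $k$ of $\Phi$, and put
\[
f=M^{-1}\nabla\hat\Phi .
\]
Our two other hypotheses involve only this polynomial map and the set $\Bath$.

\smallskip
\textbf{(H2): No hidden mode.} If $c\in(\C^n)^\Ver$ and $\mu\in\C$ satisfy
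$f(c)=\mu c$, and if $c_b=0$ for all $b\in\Bath$, then $c=0$.

\smallskip
\textbf{(H3): Rank condition.} The only linear subspace of $(\R^n)^\Ver$ that
contains the vectors supported in $\Bath$ and is mapped into itself by $f$ is
the whole space.

\smallskip
For a linear map $f$ these would be the tests of Hautus and Kalman. We write
$P_t$ for the semigroup of $(S)$, we set $T_*=\max_bT_b$, and we use the weight
$W=e^{\theta H}$ with the norm $\|\varphi\|_W=\sup|\varphi|/W$.

\begin{theo}\label{th:main}
Let $0<\theta<1/T_*$.
\begin{enumerate}[(i)]
\item The solutions of $(S)$ do not explode.
\item Under (H2), there is an invariant probability measure $\pi$ with
$\pi(W)<\infty$.
\item Under (H3), the transition probabilities have smooth densities. There is
at most one invariant probability measure, and its density is smooth.
\item Under (H2) and (H3), there are $C,c>0$ such that, for all $x$, all
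$t\ge0$ and all measurable $\varphi$,
\[
|P_t\varphi(x)-\pi(\varphi)|\le Ce^{-ct}\|\varphi\|_W\,W(x).
\]
\end{enumerate}
\end{theo}

The shape of the graph is no obstacle to these hypotheses.

\begin{theo}\label{th:generic}
Fix any connected graph $G$, the integers $n$ and $k$, the masses and the
pinning potentials. There is a nonzero polynomial $\Pi$ in the coefficients of
the forms $(\hat U_e)_{e\in\Edg}$ such that, whenever $\Pi\neq0$, (H2) and (H3)
hold for every nonempty set $\Bath$.
\end{theo}

Thus a Fermi--Pasta--Ulam network on any connected graph has a unique,
exponentially attracting stationary state, as soon as $(a_e)$ avoids one
algebraic hypersurface. The lower order terms, the location of the baths, the
frictions and the temperatures are arbitrary.

Networks of identical springs need not be generic, and for them we have an
arithmetic test. When $n=1$ we write
$\hat\Phi=\frac1k\sum_ea_e(\delta_eq)^k+\frac1k\sum_vg_vq_v^k$. The harmonic
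network with the same constants has stiffness matrix
\[
(\Lambda c)_v=g_vc_v+\sum_{u\sim v}a_{uv}(c_v-c_u).
\]

\begin{theo}\label{th:modp}
Let $n=1$ and let $k-1$ be a power of an odd prime $\ell$; for instance $k=4$
and $\ell=3$. Suppose that the $a_e,g_v,m_v$ are integers and that $\ell$
divides no mass. Let $A=M^{-1}\Lambda$, with entries reduced modulo $\ell$, and
let $(\mathbf e_v)$ be the canonical basis. If the vectors $A^j\mathbf e_b$,
for $0\le j<N$ and $b\in\Bath$, span $\F_\ell^N$, then (H2) and (H3) hold.
\end{theo}

\begin{coro}\label{co:crystal}
Let $G$ be a box of $\mathbb Z^3$ with $5^i\times7^j\times23^h$ sites, where
$i,j,h\ge0$. Let $n=1$, let the masses be equal, let the springs be identical
and of degree $4$, and let the pinning be harmonic or absent. If $\Bath$
contains a corner of the box, all the conclusions of Theorem~\ref{th:main} hold.
\end{coro}

We follow the method of Carmona~\cite{Car}, which simplifies that of Rey-Bellet
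and Thomas~\cite{RT}. One rescales the dynamics at high energy, passes to the
limit by continuity, and is left with one qualitative question: can the limit
system move while the thermostatted particles stand still? On a chain the
negative answer is read off site by site. On a general graph the forces exerted
by several neighbours may cancel, and that induction stops at the first
branching. Here is how our results compare with earlier ones.

\begin{itemize}
\item After the work on chains \cite{EPR,RT,Car}, the most general existence
theorem we know for superquadratic springs is due to Cuneo, Eckmann, Hairer and
Rey-Bellet~\cite{CEHR}. Their potentials are more general than ours, but their
graphs must pass the following test. Mark the baths; whenever a marked vertex
has exactly one unmarked neighbour, mark that neighbour; every vertex must end
up marked. This takes $N-1$ baths on a complete graph, and $\min(L_1,L_2)$
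baths on an $L_1\times L_2$ grid \cite{AIM}. Theorem~\ref{th:generic} and
Corollary~\ref{co:crystal} need only one. For $n=1$ their test implies (H2) and
(H3), by induction along the marking.
\item Uniqueness on networks was studied in \cite{MNV,EZ}. Cuneo and
Eckmann~\cite{CE} proved H\"ormander's condition and controllability on
arbitrary graphs with sufficiently distinct polynomial springs. This gives
uniqueness of the stationary state \emph{if there is one}, and leaves existence
open. We supply the existence and the rate. Sections~\ref{s:hypo}
and~\ref{s:control} use the ideas of \cite{CE} and of Jurdjevic and
Kupka~\cite{JK}, and contain nothing essentially new.
\item For harmonic networks the question is one of linear algebra \cite{EZ},
and generically one contact suffices \cite{LM}. Raqu\'epas~\cite{Raq} treats
perturbations that are weaker than the harmonic part at infinity. These
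arguments do not apply when $k>2$.
\item The new step is Lemma~\ref{le:limit}. It shows that an undetected motion
of the limit system, however irregular, forces the existence of a hidden mode.
Solutions of $f(c)=\mu c$ are known as Darboux points in the theory of
integrability \cite{MP}. Our tool is Bott's vanishing argument~\cite{Bott},
whose use for invariant subvarieties of projective foliations is classical
\cite{Jou,Soa,CP}. We prove the weighted version that we need. Undetected orbits
are also the obstacle for partially damped fluid models in \cite{BBCL}, where
they are excluded by transversality when more than a third of the modes are
damped.
\item Some exceptional set is unavoidable. If two identical leaves without baths
hang from the same vertex, the set where they move together is invariant. At
equal temperatures it carries a second invariant measure. Apart from the
networks covered by Theorem~\ref{th:main}, we do not decide what happens on the
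exceptional set. In particular, rotation invariant potentials with $n\ge2$
violate (H2) as soon as some vertex has no bath, because their gradients vanish
on complex null vectors.
\end{itemize}

\section{Non explosion}\label{s:explosion}

Adding constants, we may assume that all the potentials are nonnegative, so that
$W\ge1$. The generator of $(S)$ is
\[
L=M^{-1}p\cdot\partial_q-\nabla\Phi\cdot\partial_p
+\sum_{b\in\Bath}\gamma_b\big(m_bT_b\Delta_{p_b}-p_b\cdot\partial_{p_b}\big).
\]
Its Hamiltonian part annihilates $W$. With $C_0=n\sum_b\gamma_bT_b$ we get
\[
LW=\theta W\Big(C_0-\sum_b\gamma_b(1-\theta T_b)\frac{|p_b|^2}{m_b}\Big)
\le\theta C_0W.
\]
Since $W$ has compact sublevel sets, Khasminskii's criterion
(see \cite{RB}) shows that the solutions are global, that $P_t$ is Feller, and
that
\begin{equation}\label{eq:growth}
P_tW\le e^{\theta C_0t}W.
\end{equation}
This proves part (i) of Theorem~\ref{th:main}.

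\section{Hypoellipticity}\label{s:hypo}

In this section and the next we assume (H3). We work on $\R^{2nN}$; for an
unpinned network the conclusions pass to the quotient.

Let $X_0$ be the drift of $(S)$. Let $\Lie$ be the smallest Lie algebra of vector
fields that contains the coordinate fields of the $p_b$, $b\in\Bath$, and is
stable under $[\,\cdot\,,X_0]$. Consider the linear space
\[
\Sub=\{w\in(\R^n)^\Ver:\ Mw\cdot\partial_p\in\Lie\}.
\]
It contains the vectors supported in $\Bath$. For $w\in\Sub$,
\[
[Mw\cdot\partial_p,X_0]=w\cdot\partial_q-\sum_b\gamma_bm_bw_b\cdot\partial_{p_b},
\]
so $w\cdot\partial_q\in\Lie$. Bracketing $X_0$ with this constant field $k-1$
times gives $-(k-1)!\,\nabla\hat\Phi(w)\cdot\partial_p$. Hence $f(w)\in\Sub$.
By (H3), $\Sub$ is the whole space and $\Lie$ contains every constant field.

By H\"ormander's theorem (see \cite[Section 7]{RB}), $P_t(x,dy)$ has a density
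$p_t(x,y)$ that is smooth in $(t,x,y)$ for $t>0$, and every invariant measure
has a smooth density.

\section{The Control Problem}\label{s:control}

Replace the noise by a control. Since the control can cancel the friction, we
are led to
\[
\dot q=M^{-1}p,\qquad\dot p=-\nabla\Phi(q)+u(t),
\]
with $u(t)$ supported in $\Bath$. Let $\phi_t$ be the flow for $u=0$. Let
$\mathcal R$ be the set of $y\in\R^{2nN}$ with the following property: for all
$x$ and all $\varepsilon>0$, some control takes $x$ within $\varepsilon$ of
$x+y$ in a time less than $\varepsilon$. Solutions depend continuously on their
starting point, so $\mathcal R$ is stable under addition. Therefore
\[
\Sub'=\{w:\ (0,sMw)\in\mathcal R\text{ for all }s\in\R\}
\]
is a linear space. Short strong controls show that it contains the vectors
supported in $\Bath$.

As $\lambda\to+\infty$ we have
\begin{align*}
\phi_{1/\lambda}\big(x+\lambda(0,Mw)\big)-\lambda(0,Mw)&\longrightarrow x+(w,0),\\
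\phi_{\lambda^{1-k}}\big(x+\lambda(w,0)\big)-\lambda(w,0)&\longrightarrow
x-(0,\nabla\hat\Phi(w)).
\end{align*}
Indeed, after the translation and the change of time, the vector field converges
locally uniformly to a constant one. Let $w\in\Sub'$. The first limit gives
$(sw,0)\in\mathcal R$ for all $s\in\R$. The second then gives
$-s^{k-1}(0,Mf(w))\in\mathcal R$. As $k-1$ is odd, $f(w)\in\Sub'$. By (H3),
$\Sub'$ is the whole space, and so is $\mathcal R$.

To approach a point $y$ at time exactly $1$, go quickly near $\phi_{-1}(y)$ and
then follow the flow. The support theorem (see \cite{RB}) gives $P_1(x,O)>0$ for
all $x$ and all nonempty open sets $O$.

Choose open balls $O_0,O_1$ such that the density $p_1$ is bounded below on
$O_0\times O_1$ by a positive constant. The function $P_1(\cdot,O_0)$ is
positive and lower semicontinuous. Hence, for each compact set $K$, there is
$c_K>0$ with
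\begin{equation}\label{eq:small}
P_2(x,dy)\ge c_K\mathbf 1_{O_1}(y)\,dy\qquad(x\in K).
\end{equation}
In particular no two invariant probability measures are mutually singular, so
there is at most one. Part (iii) of Theorem~\ref{th:main} is proved.

\section{The limit system}\label{s:limit}

The system that will appear at high energy is
\begin{equation}
\dot q=M^{-1}p,\qquad\dot p=-\nabla\hat\Phi(q),\tag{$S^\infty$}
\end{equation}
with energy $H_\infty=\frac12p\cdot M^{-1}p+\hat\Phi(q)$.

\begin{lemm}\label{le:limit}
Assume (H2). If a real solution of $(S^\infty)$ satisfies $p_b=0$ on $[0,1]$ for
all $b\in\Bath$, then it is constant and $H_\infty=0$.
\end{lemm}

The proof takes place in $\Omega=\C^{2nN}\setminus\{0\}$. Give weight $1$ to the
coordinates of $q$ and weight $h=k/2$ to those of $p$. The group $\C^*$ acts by
$t\cdot(q,p)=(tq,t^hp)$. Consider the holomorphic vector fields
\[
R=q\cdot\partial_q+h\,p\cdot\partial_p,\qquad
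X=M^{-1}p\cdot\partial_q-\nabla\hat\Phi(q)\cdot\partial_p.
\]
The first generates the action and vanishes nowhere on $\Omega$. The second
raises the weight of a homogeneous polynomial by $h-1$, so the action multiplies
it by a scalar. We call a subset of $\Omega$ \emph{stable} if it is Zariski
closed in $\Omega$ and invariant under both $\C^*$ and the local flow of $X$.

\begin{lemm}\label{le:bott}
Every nonempty stable set contains a point at which $X$ is a multiple of $R$.
\end{lemm}

\begin{proof}
Among the nonempty stable subsets of the given set, choose one of least
dimension. Its singular locus is preserved by the action and by the flow, which
are local biholomorphisms. This locus is therefore stable and of smaller
dimension, hence empty. Passing to a connected component, we obtain a stable
connected complex manifold $Y$, of dimension $d+1$ say. Both $R$ and $X$ are
tangent to $Y$. Suppose that they are linearly independent at every point of
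$Y$. Then $d\ge1$.

The quotient $Y/\C^*$ is a compact complex orbifold of dimension $d$. Its
differential forms are the \emph{basic} forms on $Y$, that is, the invariant
forms annihilated by contraction with $R$ and $\bar R$. The operators $\partial$
and $\db$ preserve them, and Stokes' formula holds on $Y/\C^*$.

Let $\rho=\sum_i|q_i^h|^2+\sum_i|p_i|^2$, the sums being over scalar
coordinates, and let $\alpha=h^{-1}\partial\log\rho$. This $(1,0)$-form is
invariant and $\alpha(R)=1$. The form $\db\alpha$ is a nonzero constant multiple
of the pull-back of the Fubini--Study form by the map $(q,p)\mapsto[q_i^h:p_i]$.
On $Y/\C^*$ this map has finite fibres, hence generic rank $d$. The pull-back is
thus semipositive, and positive on a nonempty open set. It follows that
\begin{equation}\label{eq:volume}
\int_{Y/\C^*}(\db\alpha)^d\neq0.
\end{equation}

The Hermitian metric
$\langle\cdot,\cdot\rangle=\rho^{-1/h}|dq|^2+\rho^{-1}|dp|^2$ is invariant, and
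so is the line field $\C X$. Let $\nu\neq0$ be the component of $R$ orthogonal
to $X$, and define on $Y$ the $(1,0)$-form
$\beta=\langle\cdot,\nu\rangle/\langle\nu,\nu\rangle$. It is smooth and
invariant, with $\beta(R)=1$ and $\beta(X)=0$. Hence $\eta=\beta-\alpha$ is
basic, and so is $\db\beta=\db\alpha+\db\eta$. Because $X$ is holomorphic,
\[
\iota_X\db\beta=-\db\big(\beta(X)\big)=0.
\]
The basic form $(\db\beta)^d$ has top degree and is annihilated by a vector
transverse to the orbits, so it vanishes. On the other hand,
\[
(\db\beta)^d-(\db\alpha)^d=\db\psi,\qquad
\psi=\eta\wedge\sum_{j=0}^{d-1}(\db\alpha)^j\wedge(\db\beta)^{d-1-j}.
\]
The form $\psi$ is basic of type $(d,d-1)$. Therefore $\partial\psi=0$ and
$\db\psi=d\psi$. Stokes' formula now contradicts \eqref{eq:volume}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:limit}]
Let $I$ be the ideal of complex polynomials in $(q,p)$ that vanish along the
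solution on $[0,1]$. Differentiating in time shows that $XI\subset I$. For a
nonzero polynomial $P$, let $P^{\rm top}$ be its homogeneous component of
highest weight. The $P^{\rm top}$, for $P\in I\setminus\{0\}$, span a graded
ideal $J$. Since $X(P^{\rm top})$ is either zero or $(XP)^{\rm top}$, we have
$XJ\subset J$. The zero set $Z$ of $J$ in $\Omega$ is therefore stable: at a
point of $Z$, all the derivatives $X^jP$ of any $P\in J$ vanish.

For $b\in\Bath$ the position $q_b$ is constant along the solution. So the
coordinates of $q_b-q_b(0)$ belong to $I$, those of $q_b$ belong to $J$, and
$q_b=0$ on $Z$.

Suppose that $Z$ is not empty. Lemma~\ref{le:bott} provides $(c,p)\in Z$ and
$\lambda\in\C$ with
\[
M^{-1}p=\lambda c,\qquad-\nabla\hat\Phi(c)=\lambda hp.
\]
Then $c\neq0$, because $(c,p)\ne0$. Moreover $f(c)=-h\lambda^2c$ and $c_b=0$ for
all $b\in\Bath$. This contradicts (H2).

So $Z$ is empty, and by the Nullstellensatz $J$ contains all the monomials of
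large enough weight. By induction on the weight, every polynomial is congruent
modulo $I$ to one of bounded weight. Thus $\C[q,p]/I$ is finite dimensional.
Each coordinate of the solution then satisfies a nontrivial polynomial equation,
and is constant by continuity. Hence $p=0$ and $\nabla\hat\Phi(q)=0$, and
Euler's identity gives $\hat\Phi(q)=0$.
\end{proof}

\section{Scaling}\label{s:scaling}

The energy absorbed by friction up to time $t$ is
\[
D_t=\int_0^t\sum_{b\in\Bath}\gamma_b\frac{|p_b(s)|^2}{m_b}\,ds.
\]
The next lemma is deterministic: $(S)$ is read as an integral equation driven by
a continuous path $B$. The division into two cases in its proof is borrowed from
\cite{CEHR}.

\begin{lemm}\label{le:scaling}
Assume (H2). For every $r>0$ there is $E_0$ such that every solution of $(S)$
with $H(x(0))\ge E_0$ and $\sup_{[0,1]}|B|\le r$ satisfies $D_1>r$.
\end{lemm}

\begin{proof}
Otherwise there is a sequence of solutions with $\sup_{[0,1]}|B|\le r$ and
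$D_1\le r$, whose initial energies $E$ tend to infinity. We omit the index of
the sequence, and we pass to subsequences freely. Put
\[
\xi_b(t)=-\gamma_b\int_0^tp_b\,ds+\sqrt{2\gamma_bm_bT_b}\,B_b(t)\quad(b\in\Bath),
\qquad\xi_v=0\quad(v\notin\Bath),
\]
and $\tilde p=p-\xi$. On $[0,1]$ the function $\xi$ is bounded uniformly along
the sequence, and so is $\int_0^1|\tilde p_b|^2dt$ for $b\in\Bath$. We have
\begin{equation}\label{eq:tilde}
\dot q=M^{-1}(\tilde p+\xi),\qquad\dot{\tilde p}=-\nabla\Phi(q).
\end{equation}
By (H1),
\[
|\nabla U_e|\le C(1+U_e)^{1-1/k},\qquad|\nabla V_v|\le C(1+V_v)^{1-1/k_v}.
\]
The derivative of $\tilde H=H(q,\tilde p)$ is $\nabla\Phi\cdot M^{-1}\xi$, which
is at most $C(1+\tilde H)^{1-1/k}$ in absolute value. Hence $\tilde H/E\to1$
uniformly on $[0,1]$. As $G$ is connected, $|q_u-q_v|\le CE^{1/k}$ for all
vertices $u,v$.

Let $H_0(t)$ be $\tilde H(t)$ minus the pinning terms of degree less than $k$.
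Fix a vertex $b_0\in\Bath$.

\smallskip
\textbf{First case.} There are $\delta>0$ and times $t_0\in[0,\frac12]$ with
$H_0(t_0)\ge\delta E$. Put $\tau=E^{1/k-1/2}$, which tends to zero. Let $a=0$ if
some pinning potential has degree $k$, and $a=q_{b_0}(t_0)$ otherwise. For
$0\le s\le1$ define
\[
Q_v(s)=E^{-1/k}\big(q_v(t_0+\tau s)-a\big),\qquad
P_v(s)=E^{-1/2}\tilde p_v(t_0+\tau s).
\]
The energy bound shows that $Q(0)$ and $P$ are bounded. The first equation of
\eqref{eq:tilde} becomes $Q'=M^{-1}P+o(1)$, so $Q$ is bounded too. A pinning
force of degree $k_v<k$ is $O(E^{1-1/k_v})=o(E^{1-1/k})$. The second equation
therefore becomes $P'=-\nabla\hat\Phi(Q)+o(1)$, uniformly in $s$.

By Ascoli's theorem, $(Q,P)$ converges uniformly to a solution of $(S^\infty)$.
Its energy is $\lim H_0(t_0)/E\ge\delta$. But for $b\in\Bath$,
\[
\int_0^1|P_b|^2ds\le\frac1{E\tau}\int_0^1|\tilde p_b|^2dt\le CE^{-1/2-1/k}\longrightarrow0.
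\]
This contradicts Lemma~\ref{le:limit}.

\smallskip
\textbf{Second case.} We have $H_0/E\to0$ uniformly on $[0,\frac12]$. The energy
is then carried by the pinning terms of degree less than $k$, and in particular
the network is pinned. Let $\kappa=\max_vk_v$. All the positions are
$O(E^{1/\kappa})$. If $\kappa=k$, the terms of lower degree are $o(E)$, which is
impossible. So $2\le\kappa<k$.

The particle $b_0$ moves by a bounded amount, and $E^{1/k}=o(E^{1/\kappa})$.
Hence all the $E^{-1/\kappa}q_v(t)$ converge, uniformly on $[0,\frac12]$, to one
and the same point $z\in\R^n$. Let $\hat V$ be the sum of the leading forms of
the pinning potentials of degree $\kappa$. Then $\hat V(z)=1$, so
$\nabla\hat V(z)\neq0$ by Euler's identity. The spring forces cancel in the total
momentum, which gives
\[
\frac d{dt}\sum_v\tilde p_v=-E^{1-1/\kappa}\big(\nabla\hat V(z)+o(1)\big).
\]
Over $[0,\frac12]$ the total momentum thus changes by at least
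$cE^{1-1/\kappa}\ge cE^{1/2}$, for some $c>0$. This is incompatible with a
kinetic energy that is $o(E)$.
\end{proof}

\section{Proof of the main theorem}

Assume (H2). We first convert dissipation into a contraction of $W$ by
H\"older's inequality, as in \cite{RT,Car}. It\^o's formula gives
\[
H(x(t))=H(x)+C_0t-D_t+\Mart_t,
\]
where $\Mart$ is a continuous local martingale with
$\langle\Mart\rangle_t\le2T_*D_t$. Choose conjugate exponents $\alpha,\beta>1$
with $\alpha\theta T_*<1$, and put $c=\beta\theta(1-\alpha\theta T_*)$. Then
\[
\theta(\Mart_1-D_1)\le
\Big(\theta\Mart_1-\frac{\alpha\theta^2}2\langle\Mart\rangle_1\Big)-\frac c\beta D_1.
\]
The exponential of $\alpha$ times the bracket is the value at time $1$ of a
positive local martingale started from $1$. Its expectation is at most $1$, so
\[
\frac{P_1W(x)}{W(x)}\le e^{\theta C_0}\big(\mathbb E_xe^{-cD_1}\big)^{1/\beta}.
\]
By Lemma~\ref{le:scaling}, for every $r>0$,
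\[
\limsup_{H(x)\to\infty}\mathbb E_xe^{-cD_1}\le
e^{-cr}+\mathbb P\Big(\sup_{[0,1]}|B|>r\Big).
\]
Letting $r\to\infty$, we find that $P_1W/W$ tends to zero at infinity. Together
with \eqref{eq:growth}, this yields a constant $C$ such that
\begin{equation}\label{eq:lyapunov}
P_1W\le\tfrac12W+C.
\end{equation}
From \eqref{eq:lyapunov} and \eqref{eq:growth} we get $\sup_tP_tW(x)<\infty$.
The Krylov--Bogoliubov argument produces an invariant probability measure $\pi$
with $\pi(W)<\infty$. This is part (ii).

For part (iv) we use Harris' theorem in the following form \cite{HM}. Let $P$ be
a Markov kernel and let $W\ge1$ satisfy $PW\le\varrho W+C$ with $\varrho<1$.
Suppose that, on each sublevel set of $W$, the measures $P(x,\cdot)$ dominate a
common nonzero measure. Then $P$ has a unique invariant probability measure
$\pi$, and $\|P^j\varphi-\pi(\varphi)\|_W\le C'\varrho_1^j\|\varphi\|_W$ for
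some $C'$ and some $\varrho_1<1$. By \eqref{eq:lyapunov} and \eqref{eq:small},
this applies to $P=P_2$. The bound \eqref{eq:growth} covers the intermediate
times. \qed

\section{Generic networks}\label{s:generic}

We now prove Theorem~\ref{th:generic}. Both hypotheses are preserved when
$\Bath$ is enlarged, and there are finitely many vertices. It is therefore
enough to treat $\Bath=\{b\}$. Let $\mathcal F$ be the complex vector space of
all families $(\hat U_e)$ of forms of degree $k$ in $n$ variables. We show that
each hypothesis holds off a proper algebraic subset of $\mathcal F$. The real
points of such a subset lie in the zero set of a nonzero real polynomial.

\begin{lemm}
The families for which (H2) fails lie in a proper algebraic subset of
$\mathcal F$.
\end{lemm}

\begin{proof}
Let $\hat V_v$ be the part of degree $k$ of $V_v$, possibly zero. A hidden mode
is a solution of
\begin{equation}\label{eq:mode}
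\sum_e\delta_e^{\mathsf T}\nabla\hat U_e(\delta_ec)
=\big(\mu m_vc_v-\nabla\hat V_v(c_v)\big)_{v\in\Ver},\qquad c_b=0,\quad c\neq0.
\end{equation}
The set $F=\{e:\delta_ec\ne0\}$ is nonempty because $G$ is connected. It takes
finitely many values, and we fix one that occurs. Let $r$ and $s$ be the numbers
of connected components of $(\Ver,F)$ and of $(\Ver,\Edg\setminus F)$. Then
$s\ge2$. A spanning forest of $(\Ver,F)$ has $N-r$ edges, and these must join
the $s$ components. Hence
\[
s-1\le N-r.
\]

The vector $c$ lies in the space $L_F$ of vectors that vanish at $b$ and are
constant on these $s$ components. Its dimension is $n(s-1)$. Summing
\eqref{eq:mode} over the vertices eliminates the springs:
\[
\mu\sum_vm_vc_v=\sum_v\nabla\hat V_v(c_v).
\]
Since the masses are positive, $\sum_vm_vc_v$ is not identically zero on $L_F$.
So this equation is nontrivial on $L_F\times\C$, and the admissible pairs
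$(c,\mu)$ form a set of dimension at most $n(s-1)$.

Fix such a pair. For $z\neq0$, the map $\hat U\mapsto\nabla\hat U(z)$ is onto
$\C^n$. The left side of \eqref{eq:mode} is therefore a linear function of
$(\hat U_e)$ whose rank is $n$ times that of the incidence matrix of $(\Ver,F)$,
namely $n(N-r)$. Consequently the constructible set of all solutions
$((\hat U_e),c,\mu)$ with this $F$ has dimension at most
\[
n(s-1)+\dim\mathcal F-n(N-r)\le\dim\mathcal F.
\]
It is invariant under $(c,\mu)\mapsto(tc,t^{k-2}\mu)$, so every nonempty fibre
of its projection to $\mathcal F$ has positive dimension. The image of the
projection has dimension less than $\dim\mathcal F$, and so has its Zariski
closure.
\end{proof}

\begin{lemm}\label{le:rank}
Fix $\xi\in\R^n\setminus\{0\}$. Suppose that, for each vertex $v$, the matrices
$A_u=m_u^{-1}\hat U_{uv}''(\xi)$, $u\sim v$, are invertible and have pairwise
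disjoint spectra. Then (H3) holds.
\end{lemm}

\begin{proof}
Write $\R^n_v$ for the vectors supported at $v$. Let $\Sub$ be a subspace with
$f(\Sub)\subset\Sub$ and $\R^n_v\subset\Sub$, and let $w\in\R^n_v$ have the value
$\xi$ at $v$. Then $\Sub$ is stable under the derivative $Df(w)$. Since $k>2$,
for $u\ne v$ we have
\[
(Df(w)y)_u=A_u(y_u-y_v)\quad\text{if }u\sim v,\qquad
(Df(w)y)_u=0\quad\text{otherwise}.
\]
Thus $\Sub\cap\bigoplus_{u\sim v}\R^n_u$ contains $(A_uz)_{u\sim v}$ for every
$z\in\R^n$, and it is stable under $\bigoplus_uA_u$. The projection on each
summand is a real polynomial in $\bigoplus_uA_u$, because the spectra are
disjoint. Hence $\R^n_u\subset\Sub$ for all $u\sim v$. Starting from $v=b$, we
conclude by connectedness.
\end{proof}

The assumption of Lemma~\ref{le:rank} says that finitely many determinants and
resultants do not vanish. It holds for $\hat U_e=a_e|x|^k$ when the $a_e$ are of
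widely different sizes, so it holds off a proper algebraic subset. This proves
Theorem~\ref{th:generic}.

\begin{rema}
The disorder may be put in the masses instead. Let $n=1$, fix the $a_e$, equal or
not, and take $g_v=g>0$ for all $v$. For all but finitely many $g$, (H2) and (H3)
hold for almost all masses.

Indeed, the $g\in\C$ for which $\nabla\hat\Phi$ has a nonzero complex root form
an algebraic set, by elimination. The equation at a coordinate of largest
modulus shows that this set is bounded, so it is finite. For other values of $g$
a hidden mode has $\mu\neq0$, and we may scale it so that $\mu=1$. Let $S$ be its
support, and take $v\notin S$ adjacent to $S$. The equation at $v$ reads
$\sum_{u\sim v}a_{uv}c_u^{k-1}=0$ and confines $c$ to a hypersurface of $\C^S$.
The masses $m_u=\partial_u\hat\Phi(c)/c_u$, $u\in S$, then lie in a set of
dimension less than $|S|$. Finally, Lemma~\ref{le:rank} gives (H3) for almost all
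masses.
\end{rema}

\section{Homogeneous crystals}\label{s:crystal}

In characteristic $\ell$, raising to the power $k-1$ is additive. The anharmonic
force then becomes the harmonic force composed with a field automorphism.

\begin{proof}[Proof of Theorem~\ref{th:modp}]
We have
\[
f(c)_v=m_v^{-1}\Big(g_vc_v^{k-1}+\sum_{u\sim v}a_{uv}(c_v-c_u)^{k-1}\Big).
\]
Let $\sigma(x)=x^{k-1}$ act coordinatewise on $\bar\F_\ell^N$. It is a power of
the Frobenius automorphism, so it fixes $\F_\ell^N$ and commutes with $A$. The
reduction of $f$ modulo $\ell$ is $c\mapsto A\sigma(c)$.

The iterates $f^{\circ j}(\mathbf e_b)$ have rational coordinates with
denominators prime to $\ell$, and they reduce to $A^j\mathbf e_b$. Some $N$ of
them have a determinant that is nonzero modulo $\ell$. These span $\R^N$, which
proves (H3).

Suppose that (H2) fails. By the Nullstellensatz there is a hidden mode $(c,\mu)$
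with coordinates in a number field. Choose an absolute value on this field that
extends the $\ell$-adic one. Divide $c$ by a coordinate of largest absolute
value, and rescale $\mu$ accordingly. Now $c$ is integral and $c_v=1$ for some
$v$, so $\mu=f(c)_v$ is integral too. Reducing, we obtain
$c\in\bar\F_\ell^N\setminus\{0\}$ and $\mu\in\bar\F_\ell$ with
\[
A\sigma(c)=\mu c,\qquad c_b=0\quad(b\in\Bath).
\]
Applying $\sigma^i$ gives $A\sigma^{i+1}(c)=\sigma^i(\mu)\sigma^i(c)$. Put
$y=\sigma^N(c)$. For $0\le j<N$ the vector $A^jy$ is then a multiple of
$\sigma^{N-j}(c)$, so it vanishes on $\Bath$. As $MA=\Lambda$ is symmetric, so is
every $MA^j$, and
\[
(My)\cdot A^j\mathbf e_b=m_b(A^jy)_b=0\qquad(0\le j<N,\ b\in\Bath).
\]
The rank condition forces $y=0$, hence $c=0$. This is a contradiction.
\end{proof}

\begin{rema}
The rank condition over $\R$ would not do. Take $k=4$ and a star with unit
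masses, no pinning, a bath at the centre and three leaves with $a_e=36,9,4$. The
harmonic network is controllable, and (H3) holds by Lemma~\ref{le:rank}. Yet the
vector $c$ equal to $0$ at the centre and to $\frac16,\frac13,-\frac12$ at the
leaves satisfies $f(c)=c$. It gives a periodic solution of $(S^\infty)$ in which
the centre never moves.
\end{rema}

\begin{proof}[Proof of Corollary~\ref{co:crystal}]
Multiplying $f$ by a positive constant changes neither (H2) nor (H3). We may
therefore take $m_v=a_e=1$ and $g_v=0$, so that $A$ is the Laplacian of the box
modulo $3$. We shall see that $A$ has $N$ distinct eigenvalues in $\bar\F_3$,
with eigenvectors that do not vanish at the corner $b=(1,1,1)$. By the symmetry
of $A$ and a Vandermonde determinant, the vectors $A^j\mathbf e_b$ then span the
whole space, and Theorem~\ref{th:modp} applies.

Consider first a path with $L$ sites, where $L$ is prime to $6$. Let
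$\zeta\in\bar\F_3$ satisfy $\zeta^{2L}=1$ and $\zeta\neq-1$. The vector
$(\zeta^x+\zeta^{1-x})_{1\le x\le L}$ is an eigenvector of the Laplacian with
eigenvalue $2-\zeta-\zeta^{-1}$, and its first coordinate $1+\zeta$ is not zero.
The set $\Theta_L$ of the numbers $\zeta+\zeta^{-1}$ has $L$ elements, so this is
the whole spectrum. The eigenvectors of the box are tensor products of such
vectors. It remains to prove that addition is injective on
$\Theta_{5^i}\times\Theta_{7^j}\times\Theta_{23^h}$. A side of length $1$ can be
ignored.

Let $L>1$ be one of the three lengths, a power of the prime $\lambda$, and let
$\eta$ be a primitive $L$-th root of unity. The elements of $\Theta_L$ have the
form $\epsilon(\eta^a+\eta^{-a})$ with $\epsilon=\pm1$, and with $\epsilon=1$ when
$a\equiv0$. The units modulo $L$ form a cyclic group of order $2d_L$, where
$d_L=(\lambda-1)L/(2\lambda)$. Hence $3^{d_L}\equiv\pm1\pmod L$, and
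$\Theta_L\subset\F_{3^{d_L}}$. The three degrees
\[
2\cdot5^{i-1},\qquad3\cdot7^{j-1},\qquad11\cdot23^{h-1}
\]
are pairwise coprime. So each of the three fields meets the compositum of the
other two in $\F_3$. If two triples have the same sum, their corresponding
entries therefore differ by elements of $\F_3$.

We claim that, for $\lambda=7$ and $\lambda=23$, two elements of $\Theta_L$ that
differ by some $z\in\F_3$ are equal. The order of $3$ is $6$ modulo $7$ and $11$
modulo $23$. Moreover $3^6\equiv43\pmod{49}$ and $3^{11}\equiv461\pmod{529}$.
It follows that in both cases $3$ and $-1$ generate the units modulo $L$. Now
suppose that
\[
P(x)=\epsilon(x^a+x^{-a})-\epsilon'(x^{a'}+x^{-a'})-z
\]
vanishes at $\eta$, the exponents being reduced to $\{0,\dots,L-1\}$. The set of
$L$-th roots of unity at which $P$ vanishes is stable under cubing and under
inversion, so it contains all the primitive ones. Thus $P$ is the product of
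$\sum_{s=0}^{\lambda-1}x^{sL/\lambda}$ by a polynomial of degree less than
$L/\lambda$. Its number of monomials is then a multiple of $\lambda\ge7$. As this
number is at most $5$, we have $P=0$. This forces $a'\equiv\pm a$ and
$\epsilon=\epsilon'$, which proves the claim.

Two triples with the same sum thus agree in their last two entries, and
therefore in the first one as well.
\end{proof}

\end{document}
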